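\documentclass[10pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{hyperref}
\usepackage{amssymb}
\usepackage{xspace}

\DeclareMathOperator{\cf}{cf}
\newcommand{\SCH}{{\rm SCH}\xspace}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tup}[1]{\left\langle#1\right\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}
\title[The strong tree property and SCH]{The strong tree property and the singular cardinals hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the singular cardinals hypothesis holds above every weakly inaccessible cardinal with the strong tree property. The same is true above a successor cardinal with the strong tree property, assuming either simultaneous stationary reflection or an instance of approachability. Consequently, if there is a weakly inaccessible cardinal then the strong tree property cannot hold at all regular cardinals above $\aleph_1$.
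\end{abstract}
\maketitle

\section{Introduction}
A regular cardinal $\kappa$ has the \emph{tree property} if every tree of height $\kappa$ with levels of size less than $\kappa$ has a cofinal branch. The \emph{strong tree property} asks the same of trees whose levels are indexed by $P_\kappa\lambda$, for all $\lambda\geq\kappa$. At an inaccessible cardinal the first property is equivalent to weak compactness and the second to strong compactness \cite{Jech}. Both can hold at small cardinals, such as $\aleph_2$ \cite{Weiss}.

Much of the work on these properties is motivated by Magidor's problem of obtaining the tree property at all regular cardinals above $\aleph_1$, and its main difficulties arise near singular cardinals. Magidor and Shelah \cite{MagidorShelah} obtained the tree property at $\aleph_{\omega+1}$, and Hayut and Magidor \cite{HayutMagidor} studied which forcing notions preserve it there. The strong tree property can also hold at $\aleph_{\omega+1}$ \cite{Fontanella}, and at many successors of singular cardinals at once \cite{AdkissonSegments}. Double successors pose a different problem. If $\mu$ is a singular strong limit cardinal then, by a theorem of Specker \cite{Specker}, the tree property at $\mu^{++}$ requires $2^\mu>\mu^+$, a failure of the singular cardinals hypothesis (\SCH). For the ordinary tree property this can be accommodated: it can hold on an interval of regular cardinals that overlaps a singular strong limit \cite{LongIntervals}.

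For the strong tree property there may be a real obstruction, since Solovay \cite{Solovay} proved that \SCH holds above a strongly compact cardinal. This leads to two well known questions (see \cite{LambieHanson} and \cite[Question 1.1]{AdkissonNarrow}). Does the strong tree property at $\kappa$ imply \SCH above $\kappa$? Can the strong tree property hold at every regular cardinal above $\aleph_1$? Viale \cite{VialePFA} derived \SCH from the proper forcing axiom. By work of Viale \cite{VialeGuessing} and Krueger \cite{Krueger} it follows from the principle ISP, and Lambie-Hanson \cite{LambieHanson} derived it from a generalized narrow system property. These principles apply to objects whose levels may be large. The strong tree property applies only when the levels have size less than $\kappa$, and when $\kappa$ is not a strong limit this is a severe restriction.

In section \ref{sec:solovay} we prove Solovay's theorem from the strong tree property at $\kappa$ whenever $\kappa$ is weakly inaccessible. No assumption on cardinal arithmetic is made, so $\kappa$ may be the continuum. We also prove it for a successor cardinal $\kappa$, provided that $\kappa$ satisfies simultaneous stationary reflection, or that the points of cofinality $\kappa$ in successors of singular cardinals are approachable, or that the universe is a $\kappa$-c.c.\ extension of a model in which $\kappa$ is weakly inaccessible. In section \ref{sec:everywhere} we deduce that the second question has a negative answer as soon as a weakly inaccessible cardinal exists. We do not settle either question in full generality. The remaining case is described in section \ref{sec:questions}.

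The use of covering matrices to prove \SCH is due to Viale \cite{VialePFA}. Lemma~\ref{lem:stable} adapts Shelah's club guessing argument for the existence of exact upper bounds (see \cite{Shelah, AbrahamMagidor}) and a reflection argument of Sharon and Viale \cite{SharonViale}. Shelah's argument was used in a related way by Kojman, Milovich and Spadaro \cite{KMS} to construct sparse cofinal families of countable sets. The new ingredient here is the inductive construction of thin covers, which yields a covering matrix with few traces on every small set.

\section{Preliminaries}
Throughout the paper $\kappa$ is a regular uncountable cardinal, and a set is \emph{small} if its cardinality is less than $\kappa$. We write $P_\kappa X$ for the set of small subsets of $X$, and $u(X)$ for the least size of a cofinal subset of $\tup{P_\kappa X,\subseteq}$. The value $u(X)$ depends only on $|X|$, and is monotone in it. For regular $\lambda\geq\kappa$ we have $u(\lambda)\geq\lambda$ and $\lambda^{<\kappa}=u(\lambda)+2^{<\kappa}$.

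\begin{definition}[\cite{Jech, Weiss}]
A \emph{$P_\kappa X$-list} is a sequence $\tup{d_x\mid x\in P_\kappa X}$ such that $d_x\subseteq x$.
\begin{enumerate}
\item The list is \emph{thin} if $\{d_y\cap x\mid x\subseteq y\in P_\kappa X\}$ is small for every $x\in P_\kappa X$.
\item A set $b\subseteq X$ is a \emph{cofinal branch} if for every $x\in P_\kappa X$ there is $y\in P_\kappa X$ such that $x\subseteq y$ and $b\cap x=d_y\cap x$.
\end{enumerate}
The cardinal $\kappa$ has the \emph{strong tree property} if for every $X$, every thin $P_\kappa X$-list has a cofinal branch.
\end{definition}

A family of stationary subsets of $\kappa$ \emph{reflects simultaneously} if there is $\zeta<\kappa$ of uncountable cofinality in which all of them are stationary. Let $S^\lambda_\theta=\{\delta<\lambda\mid\cf\delta=\theta\}$. A set $S\subseteq\lambda$ belongs to the \emph{approachability ideal} $I[\lambda]$ if there are a sequence $\tup{a_\xi\mid\xi<\lambda}$ of subsets of $\lambda$ and a club $C\subseteq\lambda$ such that every $\delta\in S\cap C$ has a cofinal subset of order type $\cf\delta$, all of whose proper initial segments are in $\{a_\xi\mid\xi<\delta\}$.

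We need two theorems of Shelah \cite{Shelah}. Proofs can also be found in \cite[Section 2]{AbrahamMagidor}.

\begin{fact}\label{fact:guessing}
Let $\theta$ be regular and uncountable. There is a sequence $\langle C_\rho\mid\rho\in S^{\theta^{++}}_\theta\rangle$, where $C_\rho$ is a club in $\rho$ of order type $\theta$, such that every club in $\theta^{++}$ contains some $C_\rho$.
\end{fact}

\begin{fact}\label{fact:scale}
Let $\nu$ be singular of uncountable cofinality $\tau$. There are an increasing continuous sequence of cardinals $\tup{\sigma_i\mid i<\tau}$ with limit $\nu$ and functions $f_\alpha\in\prod_{i<\tau}\sigma_i^+$, for $\alpha<\nu^+$, with the following property. For every $g\in\prod_{i<\tau}\sigma_i^+$ there is $\alpha$ such that $g(i)<f_\alpha(i)$ for all large $i$.
\end{fact}

We also use the following property of $\kappa$-c.c.\ forcing. If $p$ forces that $\dot y$ is a small set of ordinals, then the set of ordinals that some extension of $p$ forces into $\dot y$ is small.

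\section{Solovay's theorem from the strong tree property}\label{sec:solovay}
\begin{theorem}\label{thm:main}
Assume that $\kappa$ has the strong tree property and that one of the following holds:
\begin{enumerate}
\item[(a)] $\kappa$ is weakly inaccessible.
\item[(b)] There is a stationary $S\subseteq\kappa$ such that every family of fewer than $\kappa$ stationary subsets of $S$ reflects simultaneously.
\item[(c)] $S^{\nu^+}_\kappa\in I[\nu^+]$ for every cardinal $\nu$ with $\cf\nu<\kappa<\nu$.
\item[(d)] The universe is a $\kappa$-c.c.\ generic extension of a model in which $\kappa$ satisfies {\rm(a)}, {\rm(b)} or {\rm(c)}.
\end{enumerate}
Then $u(\lambda)=\lambda$ and $\lambda^{<\kappa}=\lambda+2^{<\kappa}$ for every regular $\lambda\geq\kappa$. In particular, $2^\mu=\mu^+$ for every singular strong limit cardinal $\mu>\kappa$.
\end{theorem}

The proof is by induction on the cardinals above $\kappa$, and the main step is at a cardinal $\nu$ of countable cofinality. There we write each $\beta<\nu^+$ as an increasing union of sets $D(k,\beta)$ of size less than $\nu$, and use the strong tree property to pass to a limit as $\beta$ tends to $\nu^+$. This requires that on each small set $x$ there are fewer than $\kappa$ traces $D(k,\beta)\cap x$.

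In \ref{subsec:jumps} we show that there are few sequences $\tup{D(k,\beta)\cap x\mid k<\omega}$ up to finite changes. In \ref{subsec:covers} we bound the number of individual traces, by closing the entries under operations obtained at the earlier stages of the induction.

\subsection{Matrices with few jumps}\label{subsec:jumps}
Call a cardinal $\nu$ \emph{relevant} if $\cf\nu<\kappa<\nu$. Given a relevant $\nu$, we let $\tau=\cf\nu$ and fix an increasing sequence of regular cardinals $\tup{\nu_k\mid k<\tau}$ with limit $\nu$, such that $\nu_0\geq\kappa$.

\begin{definition}
A \emph{$\nu$-matrix} of length $\eta\leq\nu^+$ is a family $D=\langle D(k,\beta)\mid k<\tau,\ \beta<\eta\rangle$ such that for every $\beta<\eta$:
\begin{enumerate}
\item The sets $D(k,\beta)$ are $\subseteq$-increasing in $k$, their union is $\beta$, and $|D(k,\beta)|\leq\nu_k$.
\item If $\alpha\in D(k,\beta)$ then $D(k,\alpha)\subseteq D(k,\beta)$.
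\end{enumerate}
A \emph{demand} is a sequence $\cP=\tup{\cP_\beta\mid\beta<\nu^+}$, where $\cP_\beta$ consists of at most $\nu$ subsets of $\beta$, each of size less than $\nu$. The matrix $D$ \emph{obeys} $\cP$ if for every $\beta<\eta$, every member of $\cP_\beta$ is contained in $D(k,\beta)$ for some $k$.
\end{definition}

Let $D$ be a $\nu$-matrix of length $\eta$ and let $x\subseteq\nu^+$ be small. Write $\alpha\sim_x\beta$ if $D(k,\alpha)\cap x=D(k,\beta)\cap x$ for all large $k$. If $\alpha<\beta$ then $D(k,\alpha)\subseteq D(k,\beta)$ for all large $k$, so the classes of $\sim_x$ are intervals. The least element of a class is called a \emph{jump on $x$}. The jumps on $x$ form a closed subset of $\eta$, and a jump on $x$ is a jump on every small $y\supseteq x$. We say that $D$ has \emph{few jumps} if it has fewer than $\kappa$ jumps on every small set.

\begin{definition}
The cardinal $\kappa$ is \emph{stable} if for every relevant $\nu$ there is a demand $\cP$ such that every $\nu$-matrix that obeys $\cP$, of any length, has few jumps.
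\end{definition}

With $D$ and $x$ fixed, say that $\beta<\eta$ \emph{dominates} a set $b\subseteq\eta$ if there is $k_0<\tau$ such that
\[D(k,\alpha)\cap x\subseteq D(k,\beta)\quad\text{for all }\alpha\in b\text{ and }k\geq k_0.\]
In this case every ordinal in $[\beta,\eta)$ dominates $b$. By the definition of a matrix, if $b\subseteq D(k_0,\beta)$ for some $k_0$ then $\beta$ dominates $b$.

\begin{lemma}\label{lem:bounded}
Let $\theta>\tau+|x|$ be regular, let $A\subseteq\eta$ have order type $\theta$, and let $\delta=\sup A$. If every proper initial segment of $A$ is dominated by an ordinal below $\delta$, then $\delta$ is not a limit of jumps on $x$.
\end{lemma}
\begin{proof}
For $\alpha\in A$ let
\[W_\alpha=\{\tup{k,z}\in\tau\times x\mid\exists\gamma\in A\cap\alpha,\ z\in D(k,\gamma)\}.\]
These sets increase with $\alpha$. Since $|\tau\times x|<\theta$, they are constant from some $\alpha_\star\in A$ on. Let $\beta<\delta$ dominate $A\cap\alpha_\star$. By the choice of $\alpha_\star$, $\beta$ dominates $A$. Therefore $\alpha\sim_x\beta$ for every $\alpha\in A$ above $\beta$, and there are no jumps in $(\beta,\delta)$.
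\end{proof}

\begin{lemma}\label{lem:stable}
Each of the conditions {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem~\ref{thm:main} implies that $\kappa$ is stable.
\end{lemma}
\begin{proof}
Let $\nu$ be relevant. We first define the demand. In cases (a) and (b), choose for every limit $\beta<\nu^+$ a club $E_\beta\subseteq\beta$ of order type $\cf\beta<\nu$, and let $\cP_\beta=\{E_\beta\}$. For other $\beta$ let $\cP_\beta=\emptyset$. In case (c), let $\tup{a_\xi\mid\xi<\nu^+}$ and $C$ witness that $S^{\nu^+}_\kappa\in I[\nu^+]$. Let $\tup{\gamma_\beta\mid\beta<\nu^+}$ be the increasing enumeration of $C$, let $\pi(\alpha)$ be the least $\beta$ such that $\alpha\leq\gamma_\beta$, and let
\[\cP_\beta=\{\pi[a_\xi]\cap\beta\mid\xi<\gamma_\beta,\ |a_\xi|<\kappa\}.\]

Suppose that a $\nu$-matrix $D$ obeys $\cP$ and has at least $\kappa$ jumps on a small set $x$. Let $J$ be the set of the first $\kappa$ jumps on $x$. It is closed in its supremum. We reach a contradiction in each case.

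\smallskip\noindent\emph{Case} (a). Let $\theta=(\tau+|x|)^+$. Then $\theta^{++}<\kappa$, because $\kappa$ is a limit cardinal. Fix $\langle C_\rho\mid\rho\in S^{\theta^{++}}_\theta\rangle$ as in Fact~\ref{fact:guessing}. We define an increasing continuous sequence $\tup{\alpha_i\mid i\leq\theta^{++}}$ in $J$, starting from $\min J$. Given $\tup{\alpha_j\mid j\leq i}$, let
\[b_{\rho,i}=\{\alpha_j\mid j\in C_\rho,\ j\leq i\}.\]
Choose $\alpha_{i+1}\in J$ above $\alpha_i$ such that for every $\rho$, if some member of $J$ dominates $b_{\rho,i}$ then $\alpha_{i+1}$ does. This is possible since there are fewer than $\kappa$ values of $\rho$.

Let $\beta=\alpha_{\theta^{++}}\in J$. The set $\{j<\theta^{++}\mid\alpha_j\in E_\beta\}$ is a club, so it contains some $C_\rho$. As $D$ obeys $\cP$, $\beta$ dominates $E_\beta$, and hence it dominates every $b_{\rho,i}$. By the construction, for every $i<\rho$ the set $b_{\rho,i}$ is dominated by $\alpha_{i+1}<\alpha_\rho$. Lemma~\ref{lem:bounded}, applied to $A=\{\alpha_j\mid j\in C_\rho\}$, shows that $\alpha_\rho$ is not a limit of jumps. But $A$ consists of jumps.

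\smallskip\noindent\emph{Case} (b). Let $\tup{\alpha_\xi\mid\xi<\kappa}$ be the increasing enumeration of $J$. For $k<\tau$ and $z\in x$ let
\[S_{k,z}=\{\xi\in S\mid z\in D(k,\alpha_\xi)\}.\]
There are fewer than $\kappa$ such sets. Let $\zeta<\kappa$ be an ordinal of uncountable cofinality at which all the stationary ones reflect, and fix $k_0$ such that $E_{\alpha_\zeta}\subseteq D(k_0,\alpha_\zeta)$. Choose $\xi\in S$ above $\zeta$ that belongs to no nonstationary $S_{k,z}$.

Let $k\geq k_0$ and $z\in D(k,\alpha_\xi)\cap x$. Then $\xi\in S_{k,z}$, so $S_{k,z}$ is stationary and reflects at $\zeta$. Thus there is $\xi'\in S_{k,z}\cap\zeta$ with $\alpha_{\xi'}\in E_{\alpha_\zeta}$, and
\[z\in D(k,\alpha_{\xi'})\subseteq D(k,\alpha_\zeta).\]
It follows that $\alpha_\xi\sim_x\alpha_\zeta$. This is impossible, as they are distinct jumps.

\smallskip\noindent\emph{Case} (c). Let $\delta=\sup J$. Then $\delta<\nu^+$, and $\gamma_\delta\in C$ has cofinality $\kappa$. Let $A'$ be a cofinal subset of $\gamma_\delta$ of order type $\kappa$ whose proper initial segments are in $\{a_\xi\mid\xi<\gamma_\delta\}$. The set $A=\pi[A']$ is cofinal in $\delta$ and has order type $\kappa$. Each proper initial segment of $A$ is the image under $\pi$ of a proper initial segment of $A'$. So it belongs to $\cP_\beta$ for all large $\beta<\delta$, and it is dominated by any such $\beta$. This contradicts Lemma~\ref{lem:bounded}.
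\end{proof}

\subsection{Matrices with few traces}\label{subsec:covers}
\begin{definition}
A \emph{thin cover} of a set $X$ is a function $c\colon P_\kappa X\to P_\kappa X$ such that:
\begin{enumerate}
\item $a\subseteq c(a)$ for every $a\in P_\kappa X$.
\item $\{c(a)\mid a\subseteq x\}$ is small for every $x\in P_\kappa X$.
\end{enumerate}
\end{definition}
The existence of a thin cover of $X$ depends only on $|X|$. If $X$ is small then the constant function with value $X$ is a thin cover.

Let $\nu$ be relevant, and suppose that we have fixed a thin cover $c_X$ of every $X\subseteq\nu^+$ of size less than $\nu$. Let $D$ be a $\nu$-matrix. A small set $a$ is \emph{covered} by $D$ if it is contained in an entry of $D$. For such $a$, let $\beta(a)$ be the least $\beta$ such that $a\subseteq D(k,\beta)$ for some $k$, and let $k(a)$ be the least $k$ such that $a\subseteq D(k,\beta(a))$. Define
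\[c_D(a)=c_{D(k(a),\beta(a))}(a).\]
Then $a\subseteq c_D(a)\subseteq\beta(a)$. Let $D\restriction\beta$ denote the initial segment of $D$ of length $\beta$. If $a$ is covered by $D\restriction\beta$ then $c_{D\restriction\beta}(a)=c_D(a)$.

\begin{lemma}\label{lem:cover}
Let $x\subseteq\nu^+$ be small. If $a\subseteq x$ is covered by $D$ then $\beta(a)$ is a jump on $x$. If $D$ has few jumps then $c_D$ takes fewer than $\kappa$ values on the covered subsets of $x$.
\end{lemma}
\begin{proof}
If $\alpha\sim_x\beta(a)$ then $a\subseteq D(k,\alpha)$ for all large $k$, and hence $\alpha\geq\beta(a)$. So $\beta(a)$ is a jump.

If $D$ has few jumps, it follows that there are fewer than $\kappa$ possibilities for the set $X=D(k(a),\beta(a))$. For each of them, $c_X$ takes fewer than $\kappa$ values on the subsets of $x\cap X$. The conclusion follows from the regularity of $\kappa$.
\end{proof}

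We say that $D$ has \emph{few traces} if for every small $x$, there are fewer than $\kappa$ sets of the form $D(k,\beta)\cap x$.

\begin{lemma}\label{lem:matrix}
Assume that $\kappa$ is stable and that $\nu$ is relevant. Suppose that every set of size less than $\nu$ has a thin cover, and that $u(\nu_k)=\nu_k$ for all $k<\tau$. Then for every demand $\cP$ there is a $\nu$-matrix of length $\nu^+$ that obeys $\cP$ and has few jumps and few traces.
\end{lemma}
\begin{proof}
By enlarging $\cP$, we may assume that every $\nu$-matrix that obeys it has few jumps. Fix thin covers $c_X$ as above. We construct, by recursion on $\beta$, a matrix $D$ that obeys $\cP$ and satisfies
\begin{equation}\label{eq:closure}
\text{if }a\subseteq D(k,\beta)\text{ is covered by }D\restriction\beta,\text{ then }c_{D\restriction\beta}(a)\subseteq D(k,\beta).
\end{equation}

Suppose that $D\restriction\beta$ has been defined. It obeys $\cP$, so it has few jumps. For $Y\subseteq\beta$ and $k<\tau$ let
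\[F_k(Y)=Y\cup\bigcup_{\alpha\in Y}D(k,\alpha)\cup\bigcup\{c_{D\restriction\beta}(a)\mid a\in P_\kappa Y\text{ is covered by }D\restriction\beta\}.\]
This is a subset of $\beta$. We claim that if $|Y|\leq\nu_k$ then $|F_k(Y)|\leq\nu_k$. Only the last term needs attention. There is a cofinal subset of $P_\kappa Y$ of size at most $u(\nu_k)=\nu_k$. By Lemma~\ref{lem:cover}, the covered subsets of a single member of this family contribute fewer than $\kappa$ small sets to the union. This proves the claim.

Choose a $\subseteq$-increasing sequence $\tup{B_k\mid k<\tau}$ with union $\beta$, such that $|B_k|\leq\nu_k$ and every member of $\cP_\beta$ is contained in some $B_k$. To obtain one, enumerate $\cP_\beta\cup\{\{\alpha\}\mid\alpha<\beta\}$ in order type at most $\nu$, and let $B_k$ be the union of those among the first $\nu_k$ sets that have size at most $\nu_k$.

We define $D(k,\beta)$ by recursion on $k$. Let
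\[Y_0=B_k\cup\bigcup_{l<k}D(l,\beta),\qquad Y_{i+1}=F_k(Y_i),\]
take unions at limit stages, and let $D(k,\beta)=Y_\kappa$. Since $\tau<\kappa\leq\nu_k$, the claim gives $|Y_\kappa|\leq\nu_k$. Every small subset of $Y_\kappa$ is contained in $Y_i$ for some $i<\kappa$, so $F_k(Y_\kappa)=Y_\kappa$. Thus $D\restriction(\beta+1)$ is a $\nu$-matrix that obeys $\cP$, and \eqref{eq:closure} holds.

The resulting matrix $D$ obeys $\cP$, and so it has few jumps. To count the traces, fix a small $x\subseteq\nu^+$ and let $a=D(k,\beta)\cap x$. The set $a$ is covered by $D$, and $\beta(a)\leq\beta$.

If $\beta(a)=\beta$ then $\beta$ is a jump on $x$. There are fewer than $\kappa$ such pairs $\tup{k,\beta}$.

If $\beta(a)<\beta$ then $a\subseteq c_D(a)\subseteq D(k,\beta)$ by \eqref{eq:closure}, and therefore $a=c_D(a)\cap x$. By Lemma~\ref{lem:cover} there are fewer than $\kappa$ sets of this form.
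\end{proof}

\subsection{The induction}
The next lemma is the only place where the strong tree property is used.

\begin{lemma}\label{lem:branch}
Assume that $\kappa$ has the strong tree property. Let $\nu>\kappa$ be a cardinal of countable cofinality, and let $D$ be a $\nu$-matrix of length $\nu^+$ with few jumps and few traces. Then there is $A\subseteq\nu^+$ of size $\nu^+$ such that every small subset of $A$ is covered by $D$.
\end{lemma}
\begin{proof}
Let $X=\omega\times\nu^+$. For $x\in P_\kappa X$ let $\bar x$ be the projection of $x$ to $\nu^+$. Choose $\beta_x<\nu^+$ above all members of $\bar x$ and above all jumps on $\bar x$, and let
\[d_x=\{\tup{k,\alpha}\in x\mid\alpha\in D(k,\beta_x)\}.\]

We check that this list is thin. Fix $x$ and let $y\supseteq x$. Both $\beta_x$ and $\beta_y$ lie above all jumps on $\bar x$, so $\beta_x\sim_{\bar x}\beta_y$. Let $n<\omega$ be such that $D(k,\beta_y)\cap\bar x=D(k,\beta_x)\cap\bar x$ for all $k\geq n$. Then $d_y\cap x$ is determined by the finite sequence $\tup{D(k,\beta_y)\cap\bar x\mid k<n}$. Since $D$ has few traces, there are fewer than $\kappa$ such sequences.

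Let $b$ be a cofinal branch and let $A_k=\{\alpha\mid\tup{k,\alpha}\in b\}$. Let $a\subseteq\nu^+$ be small. Applying the definition of a branch to $\omega\times a$, we find $\beta<\nu^+$ such that
\[a\subseteq\beta\quad\text{and}\quad A_k\cap a=D(k,\beta)\cap a\text{ for all }k<\omega.\]
By considering singletons we see that $\bigcup_k A_k=\nu^+$, so some $A_k$ has size $\nu^+$. By the same formula, every small subset of $A_k$ is contained in $D(k,\beta)$ for some $\beta$.
\end{proof}

At singular cardinals of uncountable cofinality we use a standard argument, in the style of Silver's theorem.

\begin{lemma}\label{lem:silver}
Let $\nu$ be a relevant cardinal of uncountable cofinality. If $u(\sigma)\leq\sigma^+$ for every cardinal $\sigma\in[\kappa,\nu)$, then $u(\nu)\leq\nu^+$.
\end{lemma}
\begin{proof}
Fix $\tup{\sigma_i\mid i<\tau}$ and $\tup{f_\alpha\mid\alpha<\nu^+}$ as in Fact~\ref{fact:scale}, with $\sigma_0\geq\kappa$. Let $\{y^i_\xi\mid\xi<\sigma_i^+\}$ be cofinal in $P_\kappa\sigma_i$, and fix injections $e_{\alpha,i}\colon f_\alpha(i)\to\sigma_i$. For $\alpha<\nu^+$, $j<\tau$ and $\xi<\sigma_j^+$ let
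\[z_{\alpha,j,\xi}=\bigcup\{y^i_\zeta\mid i<\tau,\ \zeta<f_\alpha(i),\ e_{\alpha,i}(\zeta)\in y^j_\xi\}.\]
These sets are small, and there are at most $\nu^+$ of them. We show that they are cofinal in $P_\kappa\nu$.

Given $a\in P_\kappa\nu$, choose $g(i)<\sigma_i^+$ such that $a\cap\sigma_i\subseteq y^i_{g(i)}$. Choose $\alpha$ such that $g(i)<f_\alpha(i)$ for all large $i$. By continuity and Fodor's lemma, there are $j<\tau$ and a stationary $T\subseteq\tau$ such that $g(i)<f_\alpha(i)$ and $e_{\alpha,i}(g(i))<\sigma_j$ for all $i\in T$. The small set $\{e_{\alpha,i}(g(i))\mid i\in T\}$ is contained in some $y^j_\xi$. Then $a\cap\sigma_i\subseteq z_{\alpha,j,\xi}$ for every $i\in T$, and so $a\subseteq z_{\alpha,j,\xi}$.
\end{proof}

In order to include case (d), we allow the strong tree property to hold only in a generic extension. The extension may be trivial.

\begin{theorem}\label{thm:stable}
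Assume that $\kappa$ is stable in $V$ and has the strong tree property in a $\kappa$-c.c.\ generic extension $V[G]$. Then $u(\lambda)=\lambda$ for every regular $\lambda\geq\kappa$, both in $V$ and in $V[G]$.
\end{theorem}
\begin{proof}
The two models have the same cardinals and the same regular cardinals from $\kappa$ on, and a cofinal subset of $P_\kappa\lambda$ in $V$ remains cofinal in $V[G]$. So it is enough to prove the conclusion in $V$. Working in $V$, we show by induction on the cardinal $\nu\geq\kappa$ that:
\begin{enumerate}
\item[(i)] $u(\nu)\leq\nu$ if $\cf\nu\geq\kappa$, and $u(\nu)\leq\nu^+$ otherwise.
\item[(ii)] $\nu$ has a thin cover.
\end{enumerate}

Suppose first that $\cf\nu\geq\kappa$. Then $P_\kappa\nu=\bigcup_{\gamma<\nu}P_\kappa\gamma$. By the induction hypothesis $u(\gamma)\leq\nu$ for all $\gamma<\nu$, and (i) follows. For (ii), fix a thin cover $c_\gamma$ of each $\gamma<\nu$. For $a\in P_\kappa\nu$ let
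\[\gamma(a)=\sup\{\alpha+1\mid\alpha\in a\},\qquad c(a)=c_{\gamma(a)}(a).\]
Fix $x\in P_\kappa\nu$. If $a\subseteq x$ then $\gamma(a)=\gamma(x\cap\gamma(a))$. Since $x$ is well ordered, it has fewer than $\kappa$ initial segments, and so $\gamma(a)$ takes fewer than $\kappa$ values. For each such value $\gamma$, the function $c_\gamma$ takes fewer than $\kappa$ values on the subsets of $x\cap\gamma$. Hence $c$ is a thin cover.

Suppose now that $\nu$ is relevant. By the induction hypothesis, the assumptions of Lemma~\ref{lem:matrix} hold. If $\cf\nu>\omega$ then (i) follows from Lemma~\ref{lem:silver}.

If $\cf\nu=\omega$, let $D\in V$ be a $\nu$-matrix of length $\nu^+$ with few jumps and few traces. Every small subset of $\nu^+$ in $V[G]$ is contained in a small set from $V$, so $D$ has few jumps and few traces in $V[G]$ as well. Let $A\in V[G]$ be given by Lemma~\ref{lem:branch}. In $V[G]$, every small subset of $A$ is contained in one of the $\nu^+$ entries of $D$, and $u(D(k,\beta))\leq\nu_k$ for each entry. So in $V[G]$,
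\[u(\nu)\leq u(A)\leq\nu^+.\]
Let $p\in G$ force that $\{\dot y_\alpha\mid\alpha<\nu^+\}$ is a cofinal subset of $P_\kappa\nu$, where the sequence of names is in $V$. Let $y_\alpha$ be the set of ordinals that some extension of $p$ forces into $\dot y_\alpha$. These sets are small and they form a cofinal subset of $P_\kappa\nu$ in $V$. This proves (i).

It remains to prove (ii) for a relevant $\nu$, of either countable or uncountable cofinality. By (i), there is a cofinal family $\{y_\alpha\mid\alpha<\nu^+\}$ in $P_\kappa\nu$. Let $\cP$ be a demand such that $y_\alpha\in\cP_{\nu+\alpha}$ for every $\alpha$. By Lemma~\ref{lem:matrix} there is a $\nu$-matrix $D'$ of length $\nu^+$ that obeys $\cP$ and has few jumps. Every small subset of $\nu$ is covered by $D'$. By Lemma~\ref{lem:cover}, the function $a\mapsto c_{D'}(a)\cap\nu$ is a thin cover of $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
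By Lemma~\ref{lem:stable} and Theorem~\ref{thm:stable}, in all four cases $u(\lambda)=\lambda$ for every regular $\lambda\geq\kappa$. Hence $\lambda^{<\kappa}=\lambda+2^{<\kappa}$.

Let $\mu>\kappa$ be a singular strong limit cardinal. If $\cf\mu=\omega$ then
\[2^\mu=\mu^{\aleph_0}\leq(\mu^+)^{<\kappa}=\mu^+.\]
If $\cf\mu>\omega$, then the strong limit cardinals of countable cofinality in $(\kappa,\mu)$ form a stationary subset of $\mu$. By the previous case and Silver's theorem \cite{Silver}, $2^\mu=\mu^+$.
\end{proof}

\section{The strong tree property at all regular cardinals}\label{sec:everywhere}
\begin{theorem}\label{thm:aronszajn}
Let $\kappa$ be as in Theorem~\ref{thm:main}. Then there is a special $\mu^{++}$-Aronszajn tree for every singular strong limit cardinal $\mu>\kappa$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main} we have $2^\mu=\mu^+$, and so $(\mu^+)^{<\mu^+}=\mu^+$. Specker \cite{Specker} proved that if $\sigma^{<\sigma}=\sigma$ then there is a special $\sigma^+$-Aronszajn tree.
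\end{proof}

\begin{corollary}\label{cor:everywhere}
If there is a weakly inaccessible cardinal, then the strong tree property does not hold at all regular cardinals above $\aleph_1$. The same is true if some regular $\kappa\geq\aleph_2$ satisfies one of the conditions {\rm(b)}, {\rm(c)} and {\rm(d)} of Theorem~\ref{thm:main}.
\end{corollary}
\begin{proof}
Let $\kappa$ be the given cardinal and let $\mu$ be the least strong limit cardinal above $\kappa$. If $\kappa$ has the strong tree property then, by Theorem~\ref{thm:aronszajn}, $\mu^{++}$ does not have the tree property. In particular it does not have the strong tree property.
\end{proof}

The failure of the strong tree property that comes from a failure of \SCH is indestructible in the following sense.

\begin{corollary}
Let $\mu$ be a singular strong limit cardinal with $2^\mu>\mu^+$, and let $\kappa<\mu$ be weakly inaccessible. Then the strong tree property fails at $\kappa$, and it fails at $\kappa$ in every $\kappa$-c.c.\ generic extension.
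\end{corollary}
\begin{proof}
Otherwise Lemma~\ref{lem:stable} and Theorem~\ref{thm:stable} give $u(\lambda)=\lambda$ in the ground model, for all regular $\lambda\geq\kappa$. As in the proof of Theorem~\ref{thm:main}, this implies $2^\mu=\mu^+$.
\end{proof}

\section{Open questions}\label{sec:questions}
Suppose that $\kappa$ has the strong tree property and that \SCH fails at a strong limit cardinal above $\kappa$. By Theorem~\ref{thm:main}, $\kappa$ is a successor cardinal, simultaneous reflection as in (b) fails at $\kappa$, and $S^{\nu^+}_\kappa\notin I[\nu^+]$ for some relevant $\nu$. We do not know whether this situation can occur.
\begin{question}
Does the strong tree property at $\aleph_2$ imply \SCH? Does the strong tree property at $\aleph_{\omega+1}$ imply \SCH above $\aleph_{\omega+1}$?
\end{question}
A positive answer to either part would remove the hypothesis from Corollary~\ref{cor:everywhere}. For that purpose it is enough to find a single stable cardinal above $\aleph_1$.
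\begin{question}
Assume that every regular cardinal above $\aleph_1$ has the strong tree property. Must one of these cardinals be stable?
\end{question}

\begin{thebibliography}{99}
\bibitem{AbrahamMagidor}
U.~Abraham and M.~Magidor, \emph{Cardinal arithmetic}, Handbook of Set Theory, Springer, 2010.

\bibitem{AdkissonSegments}
W.~Adkisson, \emph{Strong tree properties along many segments of successors of singulars}, arXiv:2608.07689 (2026).

\bibitem{AdkissonNarrow}
W.~Adkisson, \emph{A note on narrow systems}, arXiv:2610.00934 (2026).

\bibitem{LongIntervals}
J.~Cummings, Y.~Hayut, M.~Magidor, I.~Neeman, D.~Sinapova, and S.~Unger, \emph{The tree property on long intervals of regular cardinals}, arXiv:2505.08118 (2025).

\bibitem{Fontanella}
L.~Fontanella, \emph{The strong tree property at successors of singular cardinals}, J. Symb. Log. \textbf{79} (2014).

\bibitem{HayutMagidor}
Y.~Hayut and M.~Magidor, \emph{Destructibility of the tree property at $\aleph_{\omega+1}$}, arXiv:1603.05526 (2016).

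\bibitem{Jech}
T.~Jech, \emph{Some combinatorial problems concerning uncountable cardinals}, Ann. Math. Logic \textbf{5} (1973).

\bibitem{KMS}
M.~Kojman, D.~Milovich, and S.~Spadaro, \emph{Noetherian type in topological products}, Israel J. Math. \textbf{202} (2014).

\bibitem{Krueger}
J.~Krueger, \emph{Guessing models imply the singular cardinal hypothesis}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem{LambieHanson}
C.~Lambie-Hanson, \emph{Narrow systems revisited}, Bull. Lond. Math. Soc. \textbf{56} (2024).

\bibitem{MagidorShelah}
M.~Magidor and S.~Shelah, \emph{The tree property at successors of singular cardinals}, Arch. Math. Logic \textbf{35} (1996).

\bibitem{SharonViale}
A.~Sharon and M.~Viale, \emph{Some consequences of reflection on the approachability ideal}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem{Shelah}
S.~Shelah, \emph{Cardinal arithmetic}, Oxford Logic Guides, vol.~29, Oxford University Press, 1994.

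\bibitem{Silver}
J.~Silver, \emph{On the singular cardinals problem}, Proceedings of the International Congress of Mathematicians (Vancouver, 1974), vol.~1, 1975.

\bibitem{Solovay}
R.~M. Solovay, \emph{Strongly compact cardinals and the GCH}, Proceedings of the Tarski Symposium, Proc. Sympos. Pure Math., vol.~25, Amer. Math. Soc., 1974.

\bibitem{Specker}
E.~Specker, \emph{Sur un probl\`eme de Sikorski}, Colloq. Math. \textbf{2} (1949).

\bibitem{VialePFA}
M.~Viale, \emph{The proper forcing axiom and the singular cardinal hypothesis}, J. Symbolic Logic \textbf{71} (2006).

\bibitem{VialeGuessing}
M.~Viale, \emph{Guessing models and generalized Laver diamond}, Ann. Pure Appl. Logic \textbf{163} (2012).

\bibitem{Weiss}
C.~Wei\ss, \emph{The combinatorial essence of supercompactness}, Ann. Pure Appl. Logic \textbf{163} (2012).
\end{thebibliography}

\end{document}
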